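\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Desc}{\mathsf{Descend}}
\newcommand{\Refl}{\mathsf{Reflect}}
\newcommand{\Lazy}{\mathsf{Lazy}}

\title{Accelerated High-Accuracy Log-Concave Sampling\\ with Subpolynomial Dimension Dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider sampling from a smooth strongly log-concave distribution on $\R^d$ with condition number $\kappa$, given a gradient oracle and one draw from a warm start. For every fixed $\eta>0$, we prove that
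$\sqrt\kappa\,(d\kappa)^{\eta}\operatorname{polylog}(d\kappa/\varepsilon)$
queries suffice for total variation error $\varepsilon$. Thus a single algorithm is accelerated in $\kappa$, subpolynomial in $d$, and polylogarithmic in $1/\varepsilon$. Earlier high-accuracy samplers need $\widetilde O(\sqrt\kappa\,d^{1/4})$ or $\widetilde O(\kappa d^{1/5})$ queries. Earlier subpolynomial samplers are not accelerated, and their cost is a power of $1/\varepsilon$. Strong convexity can be relaxed to convexity and a Poincar\'e inequality.

Our algorithm reflects both variables of the proximal sampler instead of resampling them. A lazy recursion with subcritical branching makes the reflection exponentially accurate. Feeding the current momentum back as the noise of this recursion leaves a defect that the Hessian controls, and such a defect does not slow the chain.
\end{abstract}

\section{Introduction}

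Suppose that a distribution $\pi\propto e^{-V}$ on $\R^d$ can be accessed only through the gradient of $V$. The number of queries needed to sample from it depends on the dimension $d$, the condition number $\kappa$, and the total variation error $\varepsilon$. For Gaussian targets this dependence is essentially settled, and $O(\sqrt\kappa\log(d/\varepsilon))$ queries suffice \cite{CdDLLN24,ZS26a}. The bound has the same form as Nesterov's rate in optimization.

Zhou and Suzuki \cite{ZS26b} recently showed that two parts of this picture fail for more general targets, even from a warm start. Strongly log-concave sampling needs $\exp(\Omega(\log^{1/3}d))$ queries already at $\kappa=2$. If convexity is replaced by a log-Sobolev inequality, then $\Omega(\kappa)$ queries are needed. They left the joint dependence on $d$, $\kappa$ and $\varepsilon$ open.

Their lower bounds are compatible with a cost of about $\sqrt\kappa\,d^{o(1)}\operatorname{polylog}(1/\varepsilon)$ for convex potentials. Known algorithms give up at least one of the three factors. Samplers whose cost is polylogarithmic in $1/\varepsilon$ pay a power of the dimension. This power is $d^{1/4}$ with acceleration \cite{Che26,YGC26} and $d^{1/5}$ without it \cite{CCLZ26b}. The sampler of OpenAI \cite{Ope26} removes every power of $d$, but its extension to general parameters costs $\kappa(d\kappa/\varepsilon)^{\eta}$ for each fixed $\eta>0$ \cite{GYH26}. This raises the following question.

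\begin{center}
\emph{Can one sampler be accelerated, highly accurate, and subpolynomial in the dimension?}
\end{center}

\subsection{Our Results}

We answer the question positively in the warm-start model. Table~\ref{tab} places the result among earlier bounds.

\begin{table}[t]
\centering\small
\caption{First-order query bounds. Here $\eta>0$ is any fixed constant, and $\widetilde O$ hides powers of $\log(d\kappa/\varepsilon)$. The classes are strongly log-concave (SLC), log-Sobolev (LSI), and log-concave with a Poincar\'e inequality (LC+PI).}
\label{tab}
\medskip
\begin{tabular}{lllll}
\toprule
Setting & Bound & Queries & Start & Reference\\
\midrule
Gaussian & Lower & $\Omega(\min\{d,\sqrt\kappa\})$ & Cold & \cite{ZS26a}\\
SLC, $\kappa=2$ & Lower & $\exp(\Omega(\log^{1/3}d))$ & Warm & \cite{ZS26b}\\
LSI & Lower & $\Omega(\kappa)$ & Warm & \cite{ZS26b}\\
\midrule
SLC, $\kappa=2$, $\varepsilon=\frac1{10}$ & Upper & $O(d^\eta)$ & Cold & \cite{Ope26}\\
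LSI & Upper & $O(\kappa(d\kappa/\varepsilon)^\eta)$ & Cold & \cite{GYH26}\\
LSI & Upper & $\widetilde O(\kappa d^{1/5})$ & Cold & \cite{CCLZ26b}\\
SLC & Upper & $\widetilde O(\kappa^{2/3}d^{1/3})$ & Cold & \cite{CCRZ26}\\
SLC & Upper & $\widetilde O(\sqrt\kappa\,d^{1/4})$ & Warm & \cite{Che26,YGC26}\\
SLC and LC+PI & Upper & $\widetilde O(\sqrt\kappa\,(d\kappa)^\eta)$ & Warm & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\end{table}

\begin{theorem}[\bf Informal; see Theorem~\ref{thm:main}]
For every fixed $\eta>0$, a smooth log-concave distribution with condition number $\kappa$ can be sampled to error $\varepsilon$ from a warm start with $\sqrt\kappa\,(d\kappa)^\eta\operatorname{polylog}(d\kappa/\varepsilon)$ gradient queries on every run.
\end{theorem}

When $\kappa$ is polynomial in $d$, the bound is $\widetilde O(\sqrt\kappa\,d^\eta)$ for every $\eta>0$. It remains $\sqrt\kappa\,d^{o(1)}$ for every $\varepsilon\ge\exp(-d^{o(1)})$. So, from a warm start, general log-concave targets can be sampled at the Gaussian rate up to a subpolynomial factor. By \cite{ZS26b}, this factor cannot be made polylogarithmic, and convexity cannot be dropped.

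The result has two limitations. We do not show how to produce the warm start at the same cost. The power of the logarithm is $O(\eta^{-2})$, so it grows as $\eta$ decreases.

\subsection{Technical Overview}

\paragraph{Reflection instead of resampling.}
The proximal sampler is a Gibbs sampler on a pair $(Y,X)$ whose two conditional laws are Gaussian and nearly Gaussian. Reflecting each variable about its conditional mean makes the pair move ballistically. The Gaussian reflection is exact and free. The other reflection cannot be deterministic, because it would reveal a conditional mean that few queries do not determine. It therefore has a random defect. An isotropic defect acts as friction in the flat directions and destroys acceleration. We show that a defect whose covariance is bounded by the Hessian is harmless. The proof tests a resolvent against one function and applies Bochner's identity.

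\paragraph{Gaussian answers.}
The reflection is an ODE driven by gradients of smoothed potentials. We never compute these gradients. We only draw from Gaussians centered at them. A measure-preserving flow reduces one such draw to several others, up to an exponentially small error, and the result depends only weakly on those other draws.

\paragraph{Lazy evaluation.}
Unfolding this reduction until the error is $\varepsilon$ would cost a power of $1/\varepsilon$. We unfold it only until the error is inverse polynomial in $d\kappa$, and then add a small Gaussian. With overwhelming probability, that Gaussian can be drawn without knowing the remaining error. Otherwise we call the procedure recursively at the leaves. The recursion is subcritical, so its size has exponential tails.

\paragraph{Recycling the noise.}
Apart from a negligible term, each Gaussian answer is an explicit combination of seeds plus a combination of gradients at nearby points. The second part fluctuates only where the Hessian is large. We condition the seeds so that the first part equals a Gaussian vector extracted from the current momentum. This cancels the isotropic part of the defect.

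\subsection{Other Related Work}

\paragraph{High-order samplers.}
Gaussian smoothing with high-order Picard iteration was developed in \cite{CCLZ26a}. Representing an uncomputed vector by Gaussian draws around it is the Gaussian cloud of \cite{CCLZ26b}, where auxiliary draws are also requested only rarely. Our closest precedent is \cite{Ope26}. From it we take the cumulant bound quoted in Section~\ref{sec:prelim} and the idea of centering a nested mean by a skew measure-preserving flow. We also take its removal of the final noise by repeated conditioning. Our flow uses the local Hessian as its skew matrix, and our estimates allow the order of approximation to grow with $\log(1/\varepsilon)$. The lazy step adapts the recursive sampler of Anand and Jerrum \cite{AJ22} for spin systems.

\paragraph{Acceleration.}
The proximal sampler is due to \cite{LST21}, and overrelaxation of Gibbs samplers goes back to Adler \cite{Adl81}. Reflections inside the proximal sampler are used in \cite{Che26,YGC26}. Obtaining a square-root speed-up from Bochner's identity follows the hypocoercivity arguments of \cite{CLW23,LW22}.

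\subsection{Organization}

Section~\ref{sec:prelim} fixes the model and the parameters. Section~\ref{sec:chain} proves the main theorem from two primitive moves. Section~\ref{sec:flow} constructs and discretizes the flows, Section~\ref{sec:lazy} evaluates them lazily, and Section~\ref{sec:moves} implements the two moves. Appendix~\ref{app} proves the regularity estimate behind the discretization.

\section{Preliminaries}\label{sec:prelim}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the $L^2$ norm of a random variable, and $\varphi$ for the standard Gaussian density on $\R^d$. The letter $C$ denotes absolute constants. Distances between laws are in total variation. A Gaussian of variance $\sigma^2$ has covariance $\sigma^2I$.

\subsection{Assumptions and Oracle Model}

The potential $V$ is convex and $\nabla V$ is $L$-Lipschitz. The target $\pi\propto e^{-V}$ satisfies the Poincar\'e inequality $\operatorname{Var}_\pi f\le\alpha^{-1}\E_\pi|\nabla f|^2$, and $\kappa=L/\alpha\ge1$. This covers every $\alpha$-strongly convex potential. We rescale so that $L=1$.

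The algorithm knows $d,\kappa,M,\varepsilon$ and may query $\nabla V$. It receives one sample $X_{\rm init}$ from a law whose density with respect to $\pi$ is at most $M$. Only queries are counted. A start with R\'enyi divergence $D_2\le B$ is also covered, since it is within $\varepsilon/2$ of a start with $M=4e^B/\varepsilon$.

\subsection{Smoothed Potentials}

For $0<t\le\frac12$, define
\[
U_t(y)=-\log\int e^{-V(y+\sqrt t z)}\varphi(z)\,dz,\qquad g_t=\nabla U_t,\qquad H_t=\nabla^2U_t,
\]
and let $\pi_{y,t}(dx)\propto e^{-V(x)-|x-y|^2/2t}\,dx$. For $|r|<1$, put
\[
\nu_r^{y,t}(d\zeta)=\exp\bigl(U_t(y)-U_{t(1-r^2)}(y+r\sqrt t\,\zeta)\bigr)\varphi(\zeta)\,d\zeta .
\]
Completing the square shows that this is the law of $\zeta=r(X-y)/\sqrt t+\sqrt{1-r^2}Z$, for independent $X\sim\pi_{y,t}$ and $Z\sim\varphi$. Given $\zeta$, the point $X$ has law $\pi_{y',t'}$, where $y'=y+r\sqrt t\zeta$ and $t'=t(1-r^2)$. We call a random point with the law of $y'$ a \emph{descendant of $(y,t)$ at scale $t'$}. A descendant of a descendant is a descendant.

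A \emph{split norm} of a tensor is its operator norm as a matrix, after its slots are divided into two nonempty groups. We use the all-split cumulant bound of \cite[Section~3]{Ope26}. It states the following. Suppose that a random vector has a finite moment generating function near zero and satisfies a Poincar\'e inequality with constant $\beta$. Then every split norm of its $m$th cumulant, $m\ge2$, is at most $C^mm^{Cm}\beta^{m/2}$.

\begin{lemma}[\bf Smoothing estimates]\label{lem:smooth}
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item $g_t(y)=\E_{\pi_{y,t}}\nabla V$ and $0\preceq H_t\preceq I$.
\item For $j\ge1$, every split norm of $\nabla^jH_t$ is at most $(Cj)^{Cj}t^{-j/2}$.
\item If $y'$ is a descendant of $(y,t)$ at scale $t'$, then $\E g_{t'}(y')=g_t(y)$, and
\[
\E H_{t'}(y')\preceq2H_t(y),\qquad \Cov g_{t'}(y')\preceq2tH_t(y).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
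Differentiation gives the formula for $g_t$, and $U_t$ is convex by Pr\'ekopa's theorem. Moving $y$ tilts $\pi_{y,t}$ linearly. Hence $t^{j+1}\nabla^jH_t(y)$ is the joint cumulant of $\nabla V(X)$ and $j+1$ copies of $X\sim\pi_{y,t}$. This law has Poincar\'e constant at most $t$. For $j=0$, Cauchy--Schwarz gives $H_t\preceq I$. For $j\ge1$, apply the cumulant bound to $(X,\nabla V(X))/\sqrt t$ with $\beta=2$.

For (iii), differentiate $e^{-U_t(y)}=\int e^{-U_{t'}(y+\sqrt{t-t'}z)}\varphi(z)\,dz$ twice. This gives the identity for the mean, and $\E H_{t'}=H_t+\Cov g_{t'}$. The Poincar\'e inequality for $y'$ gives $\Cov g_{t'}\preceq t\,\E H_{t'}^2\preceq t\,\E H_{t'}$. Both bounds follow because $t\le\frac12$.
\end{proof}

\begin{definition}[\bf Thin random vectors]
A random vector $D$ is $(a,a',\delta)$-\emph{thin for} a matrix $H\succeq0$ if, on a possibly enlarged probability space, there is an event $\cG$ with $\Pr(\cG^c)\le\delta$ such that
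\[
\|\ip Du\mathbf 1_{\cG}\|\le a\ip{Hu}u^{1/2}+a'|u|\qquad\text{for all }u\in\R^d .
\]
\end{definition}

The three parameters add under sums, by Minkowski's inequality and a union bound. Changing the law of $D$ by $\delta'$ adds $\delta'$ to the last parameter. The exceptional events used below come from explicit tail bounds and maximal couplings, so they depend measurably on all inputs.

\subsection{Parameters}

Let $C_0\ge10$ be the constant of Proposition~\ref{prop:systems}, and let $C_1$ be a sufficiently large absolute constant. Put
\[
\ell=\log\frac{16d\kappa M}{\varepsilon},\qquad n=\lceil C_1\ell\rceil,\qquad P=n^{C_0},\qquad
k=\max\Bigl\{100,\Bigl\lceil\Bigl(\frac{\log d\kappa}{\log n}\Bigr)^{1/3}\Bigr\rceil\Bigr\}.
\]
Then
\begin{equation}\label{eq:par}
(d\kappa)^{10}\le P^{k^3}\le e^{n/100},\qquad M/\varepsilon\le e^{n/100}.
\end{equation}
The remaining parameters are
\[
\theta=P^{-k},\quad \rho=P^{-4k^2},\quad h=\rho/P^3,\quad \tau=h/4,\quad \gamma=\sqrt{\tau/\kappa},\quad \varsigma=P^{-k^3/4}.
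\]
By \eqref{eq:par}, $\varsigma\le\gamma$.

\section{The Reflected Chain}\label{sec:chain}

\begin{theorem}[\bf Upper bound from a warm start]\label{thm:main}
Under the assumptions of Section~\ref{sec:prelim}, for every $0<\varepsilon\le\frac12$, there is an algorithm whose output is within $\varepsilon$ of $\pi$ and which makes at most
\[
\sqrt\kappa\;\ell^{C}\exp\Bigl(C(\log d\kappa)^{2/3}(\log\ell)^{1/3}\Bigr),\qquad \ell=\log\frac{16d\kappa M}{\varepsilon},
\]
gradient queries on every run. In particular, the number of queries is at most $\sqrt\kappa\,(d\kappa)^\eta\,\ell^{C/\eta^2}$ for every $\eta\in(0,1]$.
\end{theorem}

This section proves the theorem from two primitive moves, which are constructed in Sections~\ref{sec:flow}--\ref{sec:moves}.

\subsection{The Two Moves and the Algorithm}

Write $\nu_y=\nu_{1/2}^{y,h}$. This law is $1$-strongly log-concave, and integration by parts shows that its mean is $m(y)=-\frac12\sqrt h\,g_h(y)$.

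\begin{proposition}[\bf The two moves]\label{prop:moves}
There are two randomized procedures, each making at most $P^{O(k^2)}$ queries on every run, with the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item Let $e^{-7n}\le t\le h$, $r\in\{1/2,1/\sqrt3\}$ and $|\nabla V(y)|\le e^{2n}$. Then the law of $\Desc(y,t,r)$ is within $e^{-6n/5}$ of $\nu_r^{y,t}$.
\item Let $|\nabla V(y)|\le e^n$, $\zeta\sim\nu_y$ and $\zeta'=\Refl(y,\zeta)$. Then the law of $\zeta'$ is within $e^{-n}$ of $\nu_y$, and the defect
$\Xi=\zeta+\zeta'-2m(y)$
is $(\sqrt h,\gamma,e^{-n})$-thin for $H_h(y)$.
\end{enumerate}
\end{proposition}

Let $\mu=\pi*\cN(0,hI)\propto e^{-U_h}$. Let $\Gamma$ be the law of $(Y,X)$, where $Y\sim\mu$ and $X=Y+\sqrt\tau\zeta$ with $\zeta\sim\nu_Y$. Its density is proportional to $\exp(-U_{3h/4}(X)-|X-Y|^2/2\tau)$. Hence $Y$ given $X$ has law $\cN(X,\tau I)$. A \emph{ballistic step} replaces $(Y,X)$ by
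\[
Y_+=2X-Y,\qquad X_+=Y_++\sqrt\tau\,\Refl\bigl(Y_+,(X-Y_+)/\sqrt\tau\bigr).
\]
In the following algorithm, each $Z$ is a fresh standard Gaussian and $C_2$ is a large absolute constant.

\begin{enumerate}[leftmargin=2em]
\item Set $Y=X_{\rm init}+\sqrt hZ$.
\item Perform $\lceil C_2n\rceil$ rounds. In each round, do nothing with probability $\frac12$. Otherwise set $X=Y+\sqrt\tau\,\Desc(Y,h,\frac12)$, and choose one of two options with equal probability:
\begin{enumerate}
\item set $Y=X+\sqrt\tau Z$;
\item make $J$ ballistic steps, where $\Pr(J=j)=\gamma(1-\gamma)^j$ for $j\ge0$, and keep the last $Y$.
\end{enumerate}
Abort if the total number of ballistic steps exceeds $4\lceil C_2n\rceil/\gamma$.
\item Start from $(y,t)=(Y,h)$. Replace $(y,t)$ by $\bigl(y+\frac12\sqrt t\,\Desc(y,t,\frac12),\frac34t\bigr)$, and do so $20n$ times. Output $y+\sqrt tZ$.
\end{enumerate}

\subsection{Mixing of the Corrected Chain}

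For the analysis, we correct both moves by maximal couplings. The corrected $\Desc$ is exact. The corrected $\Refl(y,\cdot)$ preserves $\nu_y$ exactly, so a corrected ballistic step preserves $\Gamma$.

We have $\E_\pi|\nabla V|^2\le d$, and therefore $\E_\mu|\nabla V|^2\le4d$. By Markov's inequality, a correction occurs in a stationary move with probability at most $2e^{-n}$. Similarly, given the center $y$, the corrected defect satisfies the inequality in Proposition~\ref{prop:moves}(ii) on an event $\cG$ whose overall probability is at least $1-3e^{-n}$.

Let $\mathsf K_a$ and $\mathsf K_b$ be the corrected Markov operators of options (a) and (b) on $L^2(\mu)$. Write
\[
\mathcal E(u)=\ip u{(I-\mathsf K_a)u}=\E_\Gamma\operatorname{Var}(u(Y)\mid X).
\]

\begin{lemma}[\bf Dissipation in one round]\label{lem:mix}
Let $u$ be bounded with $\E_\mu u=0$, and put $\delta^2=\mathcal E(u)+\ip u{(I-\mathsf K_b)u}$. Then
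\[
\|u\|\le C\delta+e^{-n/5}\|u\|_\infty .
\]
\end{lemma}

\begin{proof}
Let $z_j=(Y_j,X_j)$ be the stationary sequence of corrected ballistic steps. Then $Y_0=Y_1+2\sqrt\tau\zeta$ and $Y_2=Y_1+2\sqrt\tau\zeta'$, where $\zeta,\zeta'$ are the input and output of the reflection at $Y_1$. Each has conditional law $\nu_{Y_1}$.

Let $\cL=\Delta-g_h\cdot\nabla$, and let $\psi\in C_c^\infty(\R^d)$. The measure $\mu$ has Poincar\'e constant at most $\kappa+h\le2\kappa$. This and Bochner's identity give
\begin{equation}\label{eq:boch}
\|\nabla\psi\|^2\le2\kappa\|\cL\psi\|^2,\qquad
\|\nabla^2\psi\|^2+\E_\mu\ip{H_h\nabla\psi}{\nabla\psi}=\|\cL\psi\|^2 .
\end{equation}
We study the second difference $\Psi=\psi(Y_2)-2\psi(Y_1)+\psi(Y_0)$.

\paragraph{Decomposition of $\Psi$.}
Put $B(y)=\E[\psi(Y_0)-\psi(Y_1)\mid Y_1=y]$, and define $Q$ by
\[
\psi(y+2\sqrt\tau\zeta)-\psi(y)=B(y)+2\sqrt\tau\ip{\nabla\psi(y)}{\zeta-m(y)}+Q(y,\zeta).
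\]
Then
\begin{equation}\label{eq:Psi}
\Psi=2B(Y_1)+Q(Y_1,\zeta)+Q(Y_1,\zeta')+2\sqrt\tau\ip{\nabla\psi(Y_1)}\Xi .
\end{equation}
The term $Q$ has conditional mean zero. Apply the Poincar\'e inequality first to $\nu_{Y_1}$, and then to the Gaussian law of $Y_0$ and of $Y_1$ given $X_0$. This yields
\[
\|Q\|\le2\sqrt\tau\|\nabla\psi(Y_0)-\nabla\psi(Y_1)\|\le4\tau\|\nabla^2\psi\|.
\]

To estimate $B$, write $Y_1=X_0+\sqrt\tau p$ and $Y_0=X_0-\sqrt\tau p$, where $p$ is standard Gaussian and independent of $X_0$. For $f\in L^2(\mu)$, let $f_j$ be the component of $f(X_0+\sqrt\tau p)$ of Hermite degree $j$ in $p$. Then
\[
\ip fB=-2\sum_{j\text{ odd}}\ip{f_j}{\psi_j},\qquad
\tau\ip f{\cL\psi}=-\sum_jj\ip{f_j}{\psi_j},\qquad
\tau^2\|\nabla^2\psi\|^2=\sum_jj(j-1)\|\psi_j\|^2 .
\]
Also $\mathcal E(f)=\sum_{j\ge1}\|f_j\|^2\le\|f\|^2$. The terms of degree one cancel in $B-2\tau\cL\psi$, so Cauchy--Schwarz gives
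\begin{equation}\label{eq:B}
|\ip f{B-2\tau\cL\psi}|\le3\tau\sqrt{\mathcal E(f)}\,\|\nabla^2\psi\|,\qquad\text{and hence}\qquad\|B\|\le5\tau\|\cL\psi\|.
\end{equation}

For the last term of \eqref{eq:Psi}, thinness and \eqref{eq:boch} give
\[
\|\ip{\nabla\psi(Y_1)}\Xi\mathbf 1_\cG\|\le(\sqrt h+\gamma\sqrt{2\kappa})\|\cL\psi\|\le4\sqrt\tau\|\cL\psi\|.
\]
Strong log-concavity of $\nu_y$ gives $\E|\Xi|^4\le Cd^2$. By H\"older's inequality,
\[
\E\bigl[|\nabla\psi(Y_1)|\,|\Xi|\mathbf 1_{\cG^c}\bigr]\le C\sqrt{d\kappa}\,e^{-n/4}\|\cL\psi\|.
\]
Thus $\Psi$ is the sum of a term with $L^2$ norm at most $C\tau\|\cL\psi\|$ and a term with $L^1$ norm at most $C\sqrt{\tau d\kappa}\,e^{-n/4}\|\cL\psi\|$.

\paragraph{Testing the resolvent.}
Let $\mathsf U$ be the Markov operator of one corrected ballistic step on $L^2(\Gamma)$. View $u$ as a function of the pair, and put $w=\sum_{j\ge0}\gamma(1-\gamma)^j\mathsf U^ju$. Then $\|w\|\le\|u\|$, $\|w\|_\infty\le\|u\|_\infty$, and $\ip uw=\ip u{\mathsf K_bu}$. Therefore $\|w-u\|^2\le2\delta^2$. The identity $(1-\gamma)(w-\mathsf Uw)=\gamma(u-w)$ gives $\|w-\mathsf Uw\|\le3\gamma\delta$.

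Put $\Phi(z_j)=\psi(Y_{j+1})-\psi(Y_j)$. This is a function of $z_j$, because $Y_{j+1}=2X_j-Y_j$. We have $\|\Phi\|\le2\sqrt\tau\|\nabla\psi\|\le3\tau\|\cL\psi\|/\gamma$. Since $\Psi=\Phi(z_1)-\Phi(z_0)$, stationarity yields
\[
|\E[w(z_1)\Psi]|=|\ip{w-\mathsf Uw}\Phi|\le9\tau\delta\|\cL\psi\|.
\]
On the other hand, $\E[u(Y_1)\Psi]=2\ip uB$. By \eqref{eq:B}, this differs from $4\tau\ip u{\cL\psi}$ by at most $6\tau\delta\|\cL\psi\|$. The decomposition of $\Psi$ bounds $\E[(w-u)(z_1)\Psi]$. Combining the three estimates,
\[
|\ip u{\cL\psi}|\le\Bigl(C\delta+C\sqrt{d\kappa/\tau}\,e^{-n/4}\|u\|_\infty\Bigr)\|\cL\psi\|.
\]
The functions $\cL\psi$ are dense among the centered functions in $L^2(\mu)$ \cite{CFM04}. The lemma now follows from \eqref{eq:par}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Consider the corrected chain without the abort rule. Its initial density with respect to $\mu$ is at most $M$, and this bound is preserved. Let $1+u_j$ be the density after $j$ rounds. One round has operator $\frac12I+\frac14\mathsf K_a+\frac14\mathsf K_b$. Since $\mathsf K_a$ and $\mathsf K_b$ are contractions, $\|u_{j+1}\|^2\le\|u_j\|^2-\delta_j^2/4$, where $\delta_j$ is as in Lemma~\ref{lem:mix}. The lemma gives
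\[
\|u_{j+1}\|^2\le(1-1/C)\|u_j\|^2+M^2e^{-2n/5}.
\]
For large $C_2$, the law of $Y$ after Step~2 is therefore within $CMe^{-n/5}$ of $\mu$.

The abort rule applies with probability at most $e^{-n}$, by a Chernoff bound. Each move needs a correction with probability at most $2Me^{-n}$, and there are $O(n/\gamma)$ moves. By \eqref{eq:par}, all these errors sum to at most $\varepsilon/2$.

Now run Step~3 from $Y\sim\mu$ with exact descents. Each center $y$ has law $\pi*\cN(0,tI)$, so $\E|\nabla V(y)|^2\le4d$. A draw from $\pi_{y,t}$ at the last center has law $\pi$. The last scale lies in $[e^{-7n},e^{-5n}]$. The log-Sobolev inequality for $\pi_{y,t}$ gives
\[
\operatorname{KL}\bigl(\cN(y,tI)\,\|\,\pi_{y,t}\bigr)\le t\bigl(|\nabla V(y)|^2+td\bigr).
\]
By Pinsker's inequality and Proposition~\ref{prop:moves}(i), Step~3 adds an error of at most $\varepsilon/2$.

The number of queries is $O(n/\gamma)P^{O(k^2)}=\sqrt\kappa\,n^{O(k^2)}$. Moreover,
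\[
k^2\log n\le C\log\ell+C(\log d\kappa)^{2/3}(\log\ell)^{1/3}.
\]
The second form of the bound follows from Young's inequality. \qed

\section{Two Flows and Their Discretization}\label{sec:flow}

Fix $(y,t)$ and write $\nu_r=\nu_r^{y,t}$. Define
\[
G(s,\xi)=\sqrt t\,g_{ts}(y+\sqrt t\,\xi),\qquad H(s,\xi)=\nabla_\xi G(s,\xi),
\]
so that $0\preceq H\preceq tI$. In this section and in Appendix~\ref{app}, $G_r(\zeta)$ and $H_r(\zeta)$ denote these functions at $(1-r^2,r\zeta)$. In particular, $G_0=\sqrt t\,g_t(y)$ is a constant.

\begin{proposition}[\bf Discrete systems]\label{prop:systems}
There is an absolute constant $C_0$ such that the following holds for all large $n$, with $P=n^{C_0}$, $d\le e^n$ and $t\le P^{-2}$. In each of the two cases below there are at most $P$ indices, scales $s_i$, and weights $w_{ij},v_j$ that do not depend on $V$ or $y$. The system
\begin{equation}\label{eq:sys}
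\xi_i=\xi_i^0+\sum_jw_{ij}G(s_j,\xi_j)
\end{equation}
has a unique solution. Each $y+\sqrt t\,\xi_j$ is within $e^{-2n}\sqrt t$ in $L^2$ of a descendant of $(y,t)$ at scale $ts_j$.
\begin{enumerate}[label=(\alph*),leftmargin=2em]
\item \textbf{Transport.} Let $|r_{\rm in}|,|r_{\rm out}|\le1/\sqrt2$ and $\zeta\sim\nu_{r_{\rm in}}$. Here $\xi_i^0=r_i\zeta$ and $s_i=1-r_i^2\ge\frac12$, and
\[
\sum_j|w_{ij}|\le P,\qquad\sum_j|v_j|\le P,\qquad\sum_jv_j=r_{\rm in}-r_{\rm out}.
\]
The vector $\zeta+\sum_jv_jG(s_j,\xi_j)$ is within $e^{-2n}$ in $L^2$ of a vector with law $\nu_{r_{\rm out}}$.
\item \textbf{Centering.} Let $e^{-n}\le\theta\le\frac12$ and $1\le c\le\theta/(tP^2)$. Let $Z,W,W'$ be independent standard Gaussians. Here $\xi_i^0=r_iZ+a_iW_i$, where $W_i\in\{W,W'\}$, $0\le r_i<1$ and $0\le a_i\le\sqrt{1-r_i^2}/n$. The scales are $s_i=1-r_i^2-a_i^2\ge\theta^2/2$, and
\[
\sum_j|w_{ij}|\sqrt{s_j/s_i}\le Pc/\theta,\qquad\sum_j|v_j|\sqrt{s_j}\le P\theta,\qquad\sum_jv_j=1 .
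\]
The vector $W+c\sum_jv_jG(s_j,\xi_j)$ is within $e^{-2n}$ in $L^2$ of a vector with law $\cN(cG_0,I)$.
\end{enumerate}
\end{proposition}

\subsection{A Measure-Preserving Flow}

Let $\nabla^*F=(\zeta+rG_r)\cdot F-\operatorname{div}_\zeta F$ be the adjoint of $\nabla_\zeta$ in $L^2(\nu_r)$. It acts on one slot of a tensor. For $c\ge0$, consider the flow
\begin{equation}\label{eq:flow}
\frac{d\zeta}{dr}=-G_r-cH_r\omega,\qquad\frac{d\omega}{dr}=c\,\nabla^*H_r .
\end{equation}

\begin{lemma}[\bf Invariance]\label{lem:flow}
If $(\zeta_r,\omega_r)$ has law $\nu_r\otimes\varphi$ at one time, then it has this law at every $r\in(-1,1)$. The variable $\eta_r=\omega_r-c(G_r(\zeta_r)-G_0)$ satisfies
\begin{equation}\label{eq:eta}
\frac{d\eta}{dr}=c^2rH_r^2\omega .
\end{equation}
\end{lemma}

\begin{proof}
The heat equation for $e^{-U}$ gives $\partial_sG=\frac12\Delta G-HG$. From the same equation,
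\[
\partial_r\log\nu_r=-\nabla^*G_r,\qquad(\partial_r-G_r\cdot\nabla_\zeta)G_r=\nabla^*H_r .
\]
The first identity is the continuity equation for $c=0$. The terms of \eqref{eq:flow} that contain $c$ have zero divergence with respect to $\nu_r\otimes\varphi$, since their two contributions are $\pm c\,\omega\cdot\nabla^*H_r$. The second identity shows that $G_r(\zeta_r)$ has derivative $\nabla^*H_r-crH_r^2\omega$, which proves \eqref{eq:eta}. In the variables $(\zeta,\eta)$ the field is smooth and grows at most linearly. So the flow is complete, and Liouville's formula proves the claim about its law.
\end{proof}

\begin{lemma}[\bf Regularity in time]\label{lem:reg}
Let $0\le ct\le1$, and let $(\zeta_r,\omega_r)\sim\nu_r\otimes\varphi$ follow \eqref{eq:flow}. For $1\le j\le n$, the $j$th derivative in $r$ of each of $G_r$, $H_r\omega$ and $cH_r^2\omega$ along the flow has $L^2$ norm at most
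\[
t\sqrt d\,\Bigl(\frac{n^C}{1-r^2}\Bigr)^{j+1}.
\]
\end{lemma}

The proof is in Appendix~\ref{app}.

\subsection{Proof of Proposition~\ref{prop:systems}}

We interpolate at $n$ Chebyshev nodes on an interval of length $\Delta$. Integrating the interpolant over a subinterval uses weights of total absolute value at most $n\Delta$. Differentiating it at an endpoint uses total weight at most $2n^3/\Delta$, by Markov's polynomial inequality. Both rules are exact in degree less than $n$. If $\|f^{(n)}\|\le K\Delta^{-n}$ on the interval, Taylor's formula bounds their errors by $n^CK\Delta/n!$ and $n^CK/(\Delta\,n!)$.

We call an error \emph{negligible} if its $L^2$ norm is at most $e^{Cn}/n!$. This property survives multiplication by $\sqrt d$, $1/\theta$ or $n^C$. We prove (b) first. Run \eqref{eq:flow} from $(\zeta_0,\omega_0)=(Z,W)$ to $R=\sqrt{1-\theta^2}$. We shall express every quantity through values of $G$. The \emph{size} of a combination $\sum_ju_jG(s_j,\cdot)$ is $\sum_j|u_j|\sqrt{s_j}$.

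\paragraph{Products with the Hessian.}
Let $\xi=r\zeta_r$ and $s=1-r^2$, and let $\omega$ be any standard Gaussian independent of $\xi$. Solve
\[
\omega'(a)=-G\bigl(s-a^2,\xi+a\omega(a)\bigr),\qquad\omega(0)=\omega .
\]
Given $\xi$, this is \eqref{eq:flow} with $c=0$ for the pair $(y+\sqrt t\xi,ts)$, in the time variable $a/\sqrt s$. So $y+\sqrt t(\xi+a\omega(a))$ is a descendant of $(y,t)$ at scale $t(s-a^2)$. The function $a\mapsto G(s-a^2,\xi+a\omega(a))$ has derivative $H_r\omega$ at zero.

Interpolate this function on $[0,\sqrt s/n^C]$, using Lemma~\ref{lem:reg}. Then $H_r\omega$ equals a combination of size at most $n^C$, up to $t$ times a negligible error. Its weights sum to zero. Each $\omega(a)-\omega$ is likewise a combination of size at most $n^C$.

\paragraph{The squared Hessian.}
With $r$ fixed, solve
\[
\frac{d\omega^{(1)}}{du}=-H_r\omega^{(2)},\qquad\frac{d\omega^{(2)}}{du}=H_r\omega^{(1)},\qquad(\omega^{(1)},\omega^{(2)})\big|_{u=0}=(\omega_r,W').
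\]
This is a rotation. Hence both vectors are standard Gaussian and independent of $\zeta_r$ at every time $u$, and the previous paragraph applies to their products with $H_r$. The $n$th derivatives of these products have norm at most $t^{n+1}\sqrt d$. The derivative of $H_r\omega^{(2)}$ at zero is $H_r^2\omega_r$.

Interpolate on $[0,c/\theta]$, an interval of length at most $1/t$. Then $H_r^2\omega_r$ equals a combination of size at most $n^C\theta/c$, up to $t/c$ times a negligible error. The increments of $\omega^{(1)}$ and $\omega^{(2)}$ have size at most $n^Cc/\theta$ and negligible error.

\paragraph{The main flow.}
Divide $[0,R]$ into intervals of length about $(1-r^2)/n^C$. There are at most $n^C$ intervals, because $\log(1/\theta)\le n$. Integrate the equations for $\zeta$ and $\eta$ by interpolation, using Lemma~\ref{lem:reg} and the two representations above. Since $ct\le1$, all errors are negligible. The increment $\zeta_r-Z$ has size at most $n^Cc$, and $\eta_r-W$ has size at most $n^Cc\theta$. Thus $\omega_r-W=\eta_r-W+c(G_r-G_0)$ has size at most $n^Cc$.

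\paragraph{Assembling the system.}
Let $\xi_i^\circ=r_i\zeta_{r_i}+a_i\omega(a_i)$ list all the arguments of $G$ used so far, including those with $a_i=0$ and those at $r=0$ and $r=R$. There are at most $n^C$ of them, and they correspond to descendants. Substitution shows that they satisfy a system \eqref{eq:sys} with negligible residuals. Row $i$ has size at most $n^Cc(1+a_i/\theta)$, which is at most $n^C\sqrt{s_i}\,c/\theta$.

By Lemma~\ref{lem:flow}, the vector $\eta_R+cG_R(\zeta_R)=\omega_R+cG_0$ has law $\cN(cG_0,I)$. We have represented it as $W+c\sum_jv_jG(s_j,\xi_j^\circ)$ with negligible error. The term $G_R$ has weight one and size $\theta$. The other weights sum to zero and have size at most $n^C\theta$.

Choose $C_0$ so that $P$ exceeds all these powers of $n$. The right side of \eqref{eq:sys} is a contraction in the norm $\max_i|\xi_i|/\sqrt{s_i}$, with factor at most $tPc/\theta\le\frac12$. Its solution is therefore within a negligible error of $\xi^\circ$. The same holds for the output, because $cG$ is $1$-Lipschitz in $\xi$. Negligible errors are below $e^{-2n}$ for large $n$, which proves (b).

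For (a), take $c=0$ and interpolate the equation for $\zeta$ between $r_{\rm in}$ and $r_{\rm out}$, on intervals of length $n^{-C}$. The contraction factor is at most $tP$, and the same argument applies. \qed

\section{Lazy Evaluation}\label{sec:lazy}

Put $\sigma_t=\sqrt t/\rho$. A \emph{program} $\cP$ consists of finitely many scales $t_i\le h$, known vectors $e_i$, and known weights $w_{ij}$. It defines unknown points by
\begin{equation}\label{eq:prog}
x_i=e_i+\sum_jw_{ij}g_{t_j}(x_j).
\end{equation}
Its \emph{load} is $\max_i\sum_j|w_{ij}|\sigma_{t_j}/\sqrt{t_i}$. We use the norm $|x|_*=\max_i|x_i|/\sqrt{t_i}$. In this norm the right side of \eqref{eq:prog} is Lipschitz with constant $\rho$ times the load. This constant will always be at most $\frac14$, so the $x_i$ are well defined.

An \emph{exact answer} to the request $(\cP,i)$ is a fresh draw from $\cN(g_{t_i}(x_i),\sigma_{t_i}^2I)$. A \emph{root program} has at most $P$ indices, load at most one, and scales at least $e^{-8n}$. It is \emph{bounded} if some point $y$ satisfies $|\nabla V(y)|\le e^{2n}$ and $\max_i|e_i-y|\le e^{2n}$.

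\begin{theorem}[\bf Lazy evaluation]\label{thm:lazy}
There is a procedure $\Lazy(\cP,i)$ that makes at most $P^{O(k^2)}$ queries on every run. Write $t=t_i$ and $x=x_i$. The procedure begins by drawing independent Gaussian seeds. Its \emph{visible noise} $\Pi$ is a linear combination of these seeds, with scalar coefficients that depend only on $t$, and with variance in $[(1-2\varsigma^2)\sigma_t^2,\sigma_t^2]$. For a bounded root program, its output $A$ has the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item The law of $A$ is within $e^{-3n/2}$ of the law of an exact answer.
\item $A-\Pi-g_t(x)$ is $(P^{2k^2}\sqrt t,\,2\varsigma\sigma_t,\,e^{-3n/2})$-thin for $H_t(x)$.
\end{enumerate}
\end{theorem}

Section~\ref{sec:expand} reduces a request to other requests. Section~\ref{sec:trees} truncates this reduction, and Section~\ref{sec:proc} removes the truncation error. Section~\ref{sec:thin} proves thinness.

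\subsection{Expanding a Request}\label{sec:expand}

Put $\Lambda=P^2/\theta$ and $N=\lceil\Lambda^2\rceil$. To \emph{expand} $(\cP,i)$, let $t=t_i$ and $c=2\rho/t$. Take the weights $w'_{lj},v_j$ and the numbers $r_l,a_l,s_l$ of Proposition~\ref{prop:systems}(b), and proceed as follows.

\begin{enumerate}[leftmargin=2em]
\item For every index $j$ of $\cP$, issue $N$ \emph{input requests} $(\cP,j)$, and let $\bar A_j$ be the average of their answers. Form $X=e_i+\sum_jw_{ij}\bar A_j+Z_1$, where $Z_1$ is a centered Gaussian seed of variance $t-\sum_jw_{ij}^2\sigma_{t_j}^2/N$.
\item Draw standard Gaussian seeds $W,W'$. Form $\cP'$ by appending new indices $l$ with scales $ts_l$ and equations
\[
x_l=(1-r_l)\Bigl(e_i+\sum_{j\text{ old}}w_{ij}g_{t_j}(x_j)\Bigr)+r_lX+\sqrt t\,a_lW_l+t\sum_{j\text{ new}}w'_{lj}g_{ts_j}(x_j).
\]
\item For every new index $j$, issue one \emph{output request} $(\cP',j)$, with answer $A_j$. Return $\frac12\sigma_tW+\sum_jv_jA_j+Z_2$, where $Z_2$ is a centered Gaussian seed of variance $\frac34\sigma_t^2-\sum_jv_j^2\sigma_{ts_j}^2$.
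\end{enumerate}

A root program has \emph{level} zero, and the level of $\cP'$ is one more than that of $\cP$. Scales and weights never depend on random choices.

\begin{lemma}[\bf One expansion]\label{lem:expand}
A program of level at most $n^2$ has at most $P^2$ indices, load at most $\Lambda$, and scales at least $e^{-n^3}$. If all requests issued by an expansion receive exact answers, its output is within $e^{-2n}$ of an exact answer.
\end{lemma}

\begin{proof}
An expansion adds at most $P$ indices and lowers the smallest scale by a factor of at most $2/\theta^2$. Since $(1-r_l)/\sqrt{s_l}\le1+n^{-2}$, the old terms of a new row contribute at most $1+n^{-2}$ times the old load. The new terms contribute at most $(t/\rho)Pc/\theta=2P/\theta$. Summing over at most $n^2$ levels gives load at most $\Lambda$. The variance of $Z_1$ is then nonnegative. So is that of $Z_2$, because $\sum_j|v_j|\sigma_{ts_j}\le P\theta\sigma_t$.

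With exact answers, $Z=(X-x_i)/\sqrt t$ is standard Gaussian. The new points are $x_l=x_i+\sqrt t\,\xi_l$, where $\xi$ solves the centering system for $(x_i,t)$. Given $(Z,W,W')$, the output is Gaussian with variance $\frac34\sigma_t^2$ and mean
\[
\tfrac12\sigma_t\Bigl(W+c\sum_jv_jG(s_j,\xi_j)\Bigr).
\]
By Proposition~\ref{prop:systems}(b), this mean is within $\frac12\sigma_te^{-2n}$ in $L^2$ of a vector with law $\cN(g_t(x_i),\frac14\sigma_t^2I)$. The claim follows from $\operatorname{TV}(\cN(a,\sigma^2I),\cN(a',\sigma^2I))\le|a-a'|/2\sigma$.
\end{proof}

\subsection{Truncated Trees}\label{sec:trees}

Give each request an integer \emph{budget} $b$. If $b\le0$, the request is a leaf. Otherwise expand it, giving budget $b-k$ to its input requests and $b-1$ to its output requests.

There are at most $P^2N\le P^{3k}$ input requests and at most $P$ output requests. By induction, a tree of budget $b>-k$ has at most $P^{4(b+k)}$ nodes. So two trees of budget $k^2$ together have at most $T:=P^{5k^2}$ nodes. If all leaves receive exact answers, Lemma~\ref{lem:expand} shows that the outputs are within $Te^{-2n}$ of independent exact answers.

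The next lemma shows that the leaves have very little influence. Put $\chi=2P\theta$ and $D_0=\sqrt d+2\sqrt n$.

\begin{lemma}[\bf Insensitivity to the leaves]\label{lem:insens}
Run a tree of budget $b\le k^2$ twice with the same seeds, on programs with the same weights and scales and with $|e-\tilde e|_*\le E$. Suppose that every leaf answer in each run is within $D_0\sigma_{t_j}$ of the value $g_{t_j}(x_j)$ in its own program. Then the two outputs differ by at most
\[
\bigl(\rho K_bE+2D_0\chi^b\bigr)\sigma_t,\qquad K_b=2(6P)^{\max\{b,0\}}.
\]
\end{lemma}

\begin{proof}
Write $\epsilon_b=2D_0\chi^b$. For $b\le0$, the claim follows from $|x-\tilde x|_*\le2E$ and $\epsilon_b\ge2D_0$. Let $b\ge1$. The parameters satisfy $K_b\le P^{2k^2}$ and $2P\rho\Lambda K_b\le\chi^k/2$. By induction, the two values of $X$ satisfy
\[
|X-\tilde X|/\sqrt t\le E+\Lambda(\rho K_bE+\epsilon_{b-k})\le2E+\Lambda\epsilon_{b-k}.
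\]
Since $\sqrt{s_l}\ge\theta/2$, the known vectors of the two extended programs differ by at most $E'=\frac2\theta(3E+\Lambda\epsilon_{b-k})$. By induction again, the outputs differ by at most $\sigma_t$ times
\[
P\theta(\rho K_{b-1}E'+\epsilon_{b-1})=6P\rho K_{b-1}E+2P\rho\Lambda K_{b-1}\epsilon_{b-k}+P\theta\epsilon_{b-1}\le\rho K_bE+\epsilon_b.\qedhere
\]
\end{proof}

All oracle queries are made by the following \emph{preview} of a leaf $(\cP,i)$. Starting from $z=e$, iterate
\[
z_j\leftarrow e_j+\sum_lw_{jl}\nabla V(z_l)-t_j\nabla V(z_j)
\]
until one iteration moves $z$ by at most one in the norm $|\cdot|_*$. Return $\nabla V(z_i)$.

\begin{lemma}[\bf Previews]\label{lem:preview}
The preview is within $D_0\sigma_{t_i}$ of $g_{t_i}(x_i)$.
\end{lemma}

\begin{proof}
The iteration is a contraction with factor at most $\rho\Lambda+h\le\frac12$. Let $z_j^*=x_j-t_j\nabla V(z_j^*)$ be the mode of $\pi_{x_j,t_j}$. Strong log-concavity and Lemma~\ref{lem:smooth}(i) give $|g_{t_j}(x_j)-\nabla V(z_j^*)|\le\sqrt{dt_j}$. So $z^*$ solves the fixed-point equation up to a residual of norm at most $\sqrt d$. The last iterate thus satisfies $|z-z^*|_*\le4\sqrt d$. The error of the preview is at most $5\sqrt{dt_i}\le D_0\sigma_{t_i}$.
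\end{proof}

\subsection{The Lazy Procedure}\label{sec:proc}

Put $r_*=P^{-k^3/2}$ and
\[
\varphi_*(z)=\varphi(z)e^{-r_*|z|-r_*^2/2},\qquad p=1-\int\varphi_* .
\]
Then $\varphi_*(z)\le\varphi(z-\Delta)$ whenever $|\Delta|\le r_*$. Also $p\le2r_*\sqrt d$, so \eqref{eq:par} gives $Tp\le1/P$. The procedure $\Lazy(\cP,i)$ is as follows.

\begin{enumerate}[leftmargin=2em]
\item Draw the seeds of two independent trees of budget $k^2$ for $(\cP,i)$. Draw one more centered Gaussian seed $Z_3$, of variance $(\frac12-\varsigma^2)\sigma_t^2$.
\item Run both trees with previews at the leaves. Let $\tilde a$ be the average of their outputs plus $Z_3$.
\item With probability $1-p$, draw $z$ from $\varphi_*/(1-p)$ and return $\tilde a+\varsigma\sigma_tz$.
\item Otherwise a \emph{trigger} occurs. Run both trees again with the same seeds, answering each leaf by a fresh call to $\Lazy$. Let $a$ be the average of their outputs plus $Z_3$. Let $\Delta$ be the projection of $(a-\tilde a)/(\varsigma\sigma_t)$ onto the ball of radius $r_*$. Draw $z$ from $(\varphi(\cdot-\Delta)-\varphi_*)/p$ and return $\tilde a+\varsigma\sigma_tz$.
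\end{enumerate}

The whole computation aborts at the $n$th trigger, or if a preview needs more than $T^3$ iterations. All programs therefore have level at most $nk^2\le n^2$. There are at most $1+nT$ calls, each with at most $T$ previews, and each iteration uses at most $P^2$ queries. This proves the query bound.

Define the visible noise of a leaf to be zero, and that of an expanded request to be
\[
\Pi=\tfrac12\sigma_tW+\sum_jv_j\Pi_j+Z_2,
\]
where the sum runs over its output requests. By induction, at budget $b\ge0$ its variance lies between $(1-\chi^{2b})\sigma_t^2$ and $\sigma_t^2$. The visible noise of $\Lazy$ is the average for the two trees plus $Z_3$. It has the stated variance because $\chi^{k^2}\le\varsigma$.

\begin{proof}[Proof of Theorem~\ref{thm:lazy}(i)]
Let $\Lazy^\circ$ be the ideal procedure that always computes $a$ with exact leaf answers, and returns a draw from $\cN(a,\varsigma^2\sigma_t^2I)$. Its output is within $Te^{-2n}$ of an exact answer. We show that the joint law of the seeds and the output is nearly the same under $\Lazy$ and $\Lazy^\circ$.

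\emph{One call with exact leaves.} Suppose that the calls in Step~4 return exact answers, and ignore the abort rules. The trigger is independent of the seeds, so we may imagine that $a$ is generated in every case. Given the seeds and $a$, the vector $z$ has density
\[
\varphi_*+(\varphi(\cdot-\Delta)-\varphi_*)=\varphi(\cdot-\Delta).
\]
Except with probability $Te^{-2n}$, every exact leaf answer is within $D_0$ standard deviations of its mean. On this event, Lemmas~\ref{lem:insens} and~\ref{lem:preview} with $E=0$ give
\[
|a-\tilde a|\le2D_0\chi^{k^2}\sigma_t\le r_*\varsigma\sigma_t .
\]
The projection is then inactive. So the call can be coupled with $\Lazy^\circ$, with the same seeds, to fail with probability at most $Te^{-2n}$.

\emph{The recursion.} Answer calls at recursion depth $n$ exactly. Let $\epsilon_j$ be the largest distance between a call at depth $j$ and an exact answer. Recursive calls occur only after a trigger, so
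\[
\epsilon_j\le2Te^{-2n}+pT\epsilon_{j+1},\qquad\epsilon_n=0.
\]
Hence $\epsilon_j\le4Te^{-2n}$. The same comparison shows that the seeds and output of the first call are within $4Te^{-2n}$ of those of $\Lazy^\circ$.

\emph{The abort rules.} Each call triggers independently with probability $p$. If $n$ triggers occur, they occur among the first $1+nT$ calls. This has probability at most $(2eTp)^n\le e^{-2n}$.

It remains to bound the number of iterations in a preview. Before the $n$th trigger, the computation performs $S=O(nT^2)$ operations, each forming an answer, a point $X$, or the known vectors of a program. Except with probability $e^{-2n}$, all normalized Gaussian seeds and all vectors $z$ in Steps~3 and~4 have norm at most $e^n$.

Let $y$ be the point in the definition of a bounded program. Let $\mathfrak m$ be the maximum of $e^{2n}$, the norms of the answers so far, and the distances from $y$ of the points $X$ and $e_j$ so far. By Lemma~\ref{lem:expand}, all absolute row sums are at most $e^{n^3}$. Also $|\nabla V(x)|\le e^{2n}+|x-y|$. Thus each operation, including a preview, multiplies $\mathfrak m$ by at most $e^{n^4}$. The first step of every preview therefore has norm at most $\exp(Cn^4S)$. It contracts to one within $O(n^4S)\le T^3$ iterations.

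The total error is at most $CTe^{-2n}\le e^{-3n/2}$.
\end{proof}

\subsection{Thinness of the Invisible Part}\label{sec:thin}

\begin{lemma}[\bf Inheritance]\label{lem:inherit}
Let $x'$ be within $e^{-2n}\sqrt t$ in $L^2$ of a descendant of $(x,t)$ at scale $t'\ge\theta^2t/2$. Suppose that, conditionally on data that determine $x'$, the vector $D'$ is $(a\sqrt t,a',\delta)$-thin for $H_{t'}(x')$. Then $D'+g_{t'}(x')-g_t(x)$ is
\[
\bigl(2(a+1)\sqrt t,\ a'+(a+1)\sqrt t\,e^{-n/2},\ \delta\bigr)\text{-thin for }H_t(x).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:smooth}, $g_{t'}$ is $1$-Lipschitz and $H_{t'}$ is $C/\sqrt{t'}$-Lipschitz. Part (iii) of that lemma then gives
\[
\E H_{t'}(x')\preceq2H_t(x)+e^{-n}I,\qquad
\|\ip{g_{t'}(x')-g_t(x)}u\|\le\sqrt{2t}\,\ip{H_t(x)u}u^{1/2}+\sqrt t\,e^{-2n}|u|.
\]
Integrate the conditional bound on $D'$ and apply Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lazy}(ii)]
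By the comparison above, it suffices to treat $\Lazy^\circ$, at an additional cost of $CTe^{-2n}$ in the last parameter. Consider a tree with exact leaves and budget $0\le b\le k^2$. We claim that $D=A-\Pi-g_t(x)$ is $(a_b\sqrt t,\chi^b\sigma_t,\delta_b)$-thin for $H_t(x)$, where
\[
a_b=(5P)^b-1,\qquad\delta_b=2P^bTe^{-2n}-Te^{-2n}.
\]

For $b=0$, the vector $D$ is a centered Gaussian of variance $\sigma_t^2$, and the claim holds. Let $b\ge1$. At a cost of $Te^{-2n}$, we may assume that the input requests receive exact answers. By Proposition~\ref{prop:systems}, each new point $x_j$ is then close to a descendant of $(x,t)$, as Lemma~\ref{lem:inherit} requires. Since $\sum_jv_j=1$,
\[
D=\sum_jv_j\bigl(D_j+g_{ts_j}(x_j)-g_t(x)\bigr),
\]
where $D_j$ is the corresponding vector for the $j$th output request.

We have $\sum_j|v_j|\le2P$ and $\sum_j|v_j|\sigma_{ts_j}\le\frac12\chi\sigma_t$. By Lemma~\ref{lem:inherit}, the first parameter of $D$ is at most $4P(a_{b-1}+1)\sqrt t\le a_b\sqrt t$. The second is at most
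\[
\tfrac12\chi^b\sigma_t+2P(a_{b-1}+1)\sqrt t\,e^{-n/2}\le\chi^b\sigma_t,
\]
by \eqref{eq:par}. The third is at most $Te^{-2n}+P\delta_{b-1}\le\delta_b$. This proves the claim.

Finally, average the two trees at $b=k^2$ and add the last Gaussian, whose variance is $\varsigma^2\sigma_t^2$. Since $a_{k^2}\le P^{2k^2}$ and $\chi^{k^2}\le\varsigma$, part (ii) follows.
\end{proof}

\section{Implementing the Two Moves}\label{sec:moves}

We prove Proposition~\ref{prop:moves}. Put $R=1/\sqrt2$. A transport system of Proposition~\ref{prop:systems}(a) with initial vector $\zeta$ defines the program
\[
x_i=y+r_i\sqrt t\,\zeta+t\sum_jw_{ij}g_{ts_j}(x_j).
\]
Its load is at most $2Pt/\rho\le1$, so it is a root program. Let $A_j$ be the outputs of independent calls to $\Lazy$ for its indices, and let $\Pi_j$ be their visible noises. With exact answers, $\sqrt t\sum_jv_jA_j$ is Gaussian with mean $\sum_jv_jG(s_j,\xi_j)$ and variance
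\[
\omega_t^2:=t\sum_jv_j^2\sigma_{ts_j}^2\le(Pt/\rho)^2\le P^{-4}.
\]

\paragraph{The descent.}
Use the transport from $0$ to $R$, started at a standard Gaussian $Z$. Return
\[
\Desc(y,t,r)=\sqrt2\,r\Bigl(Z+\sqrt t\sum_jv_jA_j\Bigr)+Z',
\]
where $Z'$ is a centered Gaussian of variance $1-2r^2-2r^2\omega_t^2$. If $\zeta_R\sim\nu_R^{y,t}$, then $\sqrt2\,r\zeta_R$ plus an independent Gaussian of variance $1-2r^2\ge\frac13$ has law $\nu_r^{y,t}$. The program is bounded except with probability $e^{-2n}$. By Proposition~\ref{prop:systems}(a) and Theorem~\ref{thm:lazy}(i), the error is at most $Pe^{-3n/2}+Ce^{-2n}\le e^{-6n/5}$. This proves part (i).

\paragraph{The reflection.}
Given $(y,\zeta)$, proceed as follows.
\begin{enumerate}[leftmargin=2em]
\item Draw $\zeta''=\Desc(y+\sqrt\tau\zeta,\frac34h,1/\sqrt3)$. Put
\[
\zeta_R=(\zeta+\zeta'')/\sqrt2,\qquad Z=(\zeta-\zeta'')/\sqrt2 .
\]
\item Form the program for the transport of $\zeta_R$ from $R$ to $-R$, at center $y$ and scale $h$. Here $\sum_jv_j=\sqrt2$. Let $Z'$ be a centered Gaussian seed of variance $1-\omega_h^2$, and put
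\[
\Pi=\sqrt h\sum_jv_j\Pi_j+Z'.
\]
Its variance is $1-\epsilon_*^2$ for a known number $\epsilon_*^2\le2\varsigma^2P^{-4}$.
\item Draw $Z'$ and the seeds of all the calls from their joint Gaussian law, \emph{conditioned on} $\Pi=\sqrt{1-\epsilon_*^2}\,Z$. Run the calls with these seeds and return
\[
\zeta'=-\frac1{\sqrt2}\Bigl(\zeta_R+\sqrt h\sum_jv_jA_j+Z'\Bigr).
\]
\end{enumerate}

Suppose that $\zeta\sim\nu_y$ and $|\nabla V(y)|\le e^n$. Gaussian concentration for strongly log-concave laws shows that, except with probability $Ce^{-2n}$, the descent meets its gradient condition and the program is bounded. We may therefore replace the descent by an exact one, at a cost of $2e^{-6n/5}$.

The pair $(\zeta,\zeta'')$ then has density proportional to
\[
\varphi(\zeta)\varphi(\zeta'')\exp\bigl(-U_{h/2}(y+\sqrt\tau(\zeta+\zeta''))\bigr).
\]
Hence $\zeta_R\sim\nu_R^{y,h}$, and $Z$ is standard Gaussian and independent of $\zeta_R$. It follows that the seeds in Step~3 have their unconditioned joint law and are independent of $\zeta_R$. So Theorem~\ref{thm:lazy} applies to the calls.

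The law $\nu_{-R}^{y,h}$ is the image of $\nu_R^{y,h}$ under $\zeta\mapsto-\zeta$. The argument for the descent now shows that $\zeta'$ is within $e^{-n}$ of $\nu_y$.

It remains to bound the defect. We have $\zeta=(\zeta_R+Z)/\sqrt2$ and $2m(y)=-\sqrt h\,g_h(y)$. The vector $\zeta_R$ cancels in $\zeta+\zeta'$, and the conditioning cancels almost all of $Z$. This leaves
\[
\sqrt2\,\Xi=\Bigl(1-\sqrt{1-\epsilon_*^2}\Bigr)Z-\sqrt h\sum_jv_j\bigl(A_j-\Pi_j-g_h(y)\bigr).
\]
Apply Theorem~\ref{thm:lazy}(ii) and Lemma~\ref{lem:inherit} to each summand, and use $\sum_j|v_j|\le P$. We find that $\Xi$ is thin for $H_h(y)$. Its first parameter is at most
\[
3P^{2k^2+1}h\le\sqrt h,
\]
because $\sqrt h=P^{-2k^2-3/2}$. Its second parameter is at most
\[
\epsilon_*^2+P\sqrt h\,\bigl(2\varsigma\sigma_h+2P^{2k^2}\sqrt h\,e^{-n/2}\bigr)\le\varsigma\le\gamma,
\]
because $\sqrt h\,\sigma_h=P^{-3}$. The exceptional probabilities sum to at most $e^{-n}$. This proves part (ii). \qed

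\section{Conclusion}

From a warm start, smooth log-concave sampling admits a single algorithm that is accelerated in the condition number, subpolynomial in the dimension, and polylogarithmic in the accuracy. Three questions are not settled here. The first is whether a cold start permits the same bound. Our quadrature estimates hold for a typical momentum, and a cold start need not provide one. The second is whether the power of $\log(1/\varepsilon)$ can be made independent of $\eta$. The third is whether the cost can be capped near $d$ when $\kappa\gg d^2$, as it can for Gaussian targets.

\section*{AI Disclosure}

This manuscript was written by an AI system. Its proofs have not been refereed or formally verified.

\begin{thebibliography}{CdDLLN24}\small
\bibitem[Adl81]{Adl81} S.~L. Adler. Over-relaxation method for the Monte Carlo evaluation of the partition function for multiquadratic actions. \emph{Phys. Rev. D}, 1981.
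\bibitem[AJ22]{AJ22} K.~Anand and M.~Jerrum. Perfect sampling in infinite spin systems via strong spatial mixing. \emph{SIAM J. Comput.}, 2022.
\bibitem[CCLZ26a]{CCLZ26a} F.~Chen, S.~Chewi, J.~Lu, and M.~S. Zhang. Smoothed Picard Hamiltonian Monte Carlo. arXiv:2609.06906.
\bibitem[CCLZ26b]{CCLZ26b} F.~Chen, S.~Chewi, J.~Lu, and M.~S. Zhang. High-accuracy simulation of Picard HMC, part I: Gaussian cloud correction. arXiv:2609.38710.
\bibitem[CCRZ26]{CCRZ26} F.~Chen, S.~Chewi, A.~Rakhlin, and M.~S. Zhang. Exact simulation of diffusions and improved algorithms for log-concave sampling. arXiv:2608.05022.
\bibitem[CdDLLN24]{CdDLLN24} S.~Chewi, J.~de Dios Pont, J.~Li, C.~Lu, and S.~Narayanan. Query lower bounds for log-concave sampling. \emph{J. ACM}, 2024.
\bibitem[CFM04]{CFM04} D.~Cordero-Erausquin, M.~Fradelizi, and B.~Maurey. The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems. \emph{J. Funct. Anal.}, 2004.
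\bibitem[Che+26]{Che26} F.~Chen et al. Accelerated high-accuracy sampling from a warm start via the proximal bouncy particle sampler. Preprint, 2026.
\bibitem[CLW23]{CLW23} Y.~Cao, J.~Lu, and L.~Wang. On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics. \emph{Arch. Ration. Mech. Anal.}, 2023.
\bibitem[GYH+26]{GYH26} W.~Guo, B.~Yuan, Y.~He, J.~Liang, M.~Tao, and Y.~Chen. Subpolynomial-query proximal sampling beyond log-concavity. arXiv:2611.03442.
\bibitem[LST21]{LST21} Y.~T. Lee, R.~Shen, and K.~Tian. Structured logconcave sampling with a restricted Gaussian oracle. \emph{COLT}, 2021.
\bibitem[LW22]{LW22} J.~Lu and L.~Wang. On explicit $L^2$-convergence rate estimate for piecewise deterministic Markov processes in MCMC algorithms. \emph{Ann. Appl. Probab.}, 2022.
\bibitem[Ope26]{Ope26} OpenAI. Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, github.com/openai/math, September 2026.
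\bibitem[YGC26]{YGC26} Yuan, Guo, and Chen. Preprint on reflected proximal dynamics, 2026, as cited in \cite{ZS26b}.
\bibitem[ZS26a]{ZS26a} H.~Zhou and T.~Suzuki. On complexity of Gaussian sampling. arXiv:2610.20492.
\bibitem[ZS26b]{ZS26b} H.~Zhou and T.~Suzuki. Towards the query complexity of sampling under strong log-concavity and log-Sobolev inequalities. arXiv:2611.05813.
\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{lem:reg}}\label{app}

Put $s=1-r^2$, and let $T_j$ be $\nabla_\xi^jH(s,\xi)$ at $\xi=r\zeta$. This is a symmetric tensor of order $j+2$, and $\nabla_\zeta T_j=rT_{j+1}$. By Lemma~\ref{lem:smooth}, there is $\lambda_0=n^C/\sqrt s$ such that all split norms of $T_j$ are at most $t\lambda_0^j$ for $j\le10n$. Put $\lambda=10n\lambda_0$.

We express the time derivatives as sums of products of bounded operators. All functions below are smooth with polynomially growing derivatives, which justifies integration by parts.

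\subsection{Letters and Their Norms}

A \emph{letter} is one of the following operators on tensor-valued functions of $(\zeta,\omega)$.
\begin{itemize}[leftmargin=2em]
\item A gradient $\nabla_\zeta$ or $\nabla_\omega$, which adds a slot. Its \emph{weight} is $\lambda$.
\item An adjoint $\nabla_\zeta^*$ or $\nabla_\omega^*$ in $L^2(\nu_r\otimes\varphi)$, which removes a slot. Its weight is $\lambda$.
\item Multiplication by $T_j$, where a nonempty proper subset of its slots is contracted with slots of the function. We call the contracted slots \emph{inputs} and the others \emph{outputs}. Its weight is $t\,j!\,\lambda^j$.
\end{itemize}
Slots may be permuted freely. A \emph{word} is a composition of letters, and its weight is the product of their weights.

Let $\|F\|_m=\max_{i\le m}\lambda^{-i}\|\nabla^iF\|$, where $\nabla$ is the full gradient and tensors carry the Hilbert--Schmidt norm. For $m\le3n$ and $j\le n+1$, we claim that
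\begin{equation}\label{eq:letters}
\|\nabla F\|_m\le\lambda\|F\|_{m+1},\qquad\|\nabla^*F\|_m\le C\lambda\|F\|_{m+1},\qquad\|T_jF\|_m\le Ct\lambda^j\|F\|_m .
\end{equation}
The first bound is immediate. For the third, the Leibniz rule puts $l$ derivatives on $T_j$, and we count the new slots as outputs. This gives
\[
\|\nabla^i(T_jF)\|\le\sum_l\binom il\,t\lambda_0^{j+l}\lambda^{i-l}\|F\|_m\le e\,t\lambda^{i+j}\|F\|_m .
\]
For the second, the potential of $\nu_r\otimes\varphi$ has Hessian at most $2I$. Integration by parts therefore gives $\|\nabla^*F\|^2\le2\|F\|^2+\|\nabla F\|^2$. Moreover,
\[
\nabla^i\nabla_\zeta^*F=\nabla_\zeta^*\nabla^iF+\sum_{l\ge1}\binom il\nabla^l(\zeta+rG_r)\cdot\nabla^{i-l}F,
\]
up to permutations of slots. Each tensor $\nabla^l(\zeta+rG_r)$ has split norms at most $2\lambda_0^{l-1}$, so the sum is bounded as before. The case of $\nabla_\omega^*$ is the same with $G_r=0$. This proves \eqref{eq:letters}.

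\subsection{Differentiating a Word}

Differentiation along \eqref{eq:flow} is the operator $\mathsf D+c\,\mathsf C$, where
\[
\mathsf D=\partial_r-G_r\cdot\nabla_\zeta,\qquad
\mathsf C=(\nabla^*H_r)\cdot\nabla_\omega-(H_r\omega)\cdot\nabla_\zeta=\nabla_\zeta^*T_0\nabla_\omega-\nabla_\omega^*T_0\nabla_\zeta .
\]
The second-order terms cancel in the last expression. Thus $c\,\mathsf C$ is a sum of two words of total weight $2ct\lambda^2\le2\lambda^2$.

The operator $\mathsf D$ commutes with $\nabla_\omega$ and $\nabla_\omega^*$. Using $\mathsf DG_r=\nabla^*H_r$, we obtain
\[
[\mathsf D,\nabla_\zeta]=rT_0\nabla_\zeta,\qquad[\mathsf D,\nabla_\zeta^*]=r\nabla_\zeta^*T_0 .
\]
Differentiating $\partial_sG=\frac12\Delta G-HG$ in space gives
\[
\mathsf DT_j=\nabla_\zeta^*T_{j+1}+r\sum_{S}T_{|S|-1}\cdot T_{j+1-|S|}.
\]
Here $S$ ranges over the nonempty proper subsets of the $j+2$ slots. The first factor carries the slots in $S$, the second carries the remaining slots, and the two are contracted along one further slot.

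Multiplication by the tensor $\nabla_\zeta^*T_{j+1}$ is the sum of the two words $\nabla_\zeta^*\circ T_{j+1}$ and $T_{j+1}\circ\nabla_\zeta$. Each product in the sum over $S$ is also a word with two letters. Indeed, either $S$ contains an input and its complement contains an output, or the reverse holds. Apply first the factor that has the input, and pass the contracted slot to the other factor.

Relative to the weight of $T_j$, the total weight of these words is at most
\[
2(j+1)\lambda^2+\frac t{j!}\sum_{i=0}^j\binom{j+2}{i+1}i!\,(j-i)!\le2(j+1)\lambda^2+(j+2)^2 .
\]

Let $I$ be the constant identity matrix, so that $\mathsf DI=0$ and $\|I\|_m=\sqrt d$. The functions in the lemma are given by
\[
H_r\omega=T_0\nabla_\omega^*I,\qquad cH_r^2\omega=c\,T_0T_0\nabla_\omega^*I,\qquad
(\mathsf D+c\,\mathsf C)G_r=\nabla_\zeta^*T_0I-cr\,T_0T_0\nabla_\omega^*I .
\]
Each has total weight at most $2t\lambda$, where the powers of $c$ are included in the weight.

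One application of $\mathsf D+c\,\mathsf C$ adds at most three letters to a word, of which at most two are gradients or adjoints. It raises the largest tensor index and the degree of the coefficient in $r$ by at most one. During the first $n$ applications, it therefore multiplies the total weight by at most $Cn^3\lambda^2$.

After $j\le n$ applications, the words have at most $3j+3$ letters, and at most $2j+1$ of them are gradients or adjoints. By \eqref{eq:letters}, the $L^2$ norm of their sum applied to $I$ is at most
\[
C^{3j+3}\,(Cn^3\lambda^2)^j\cdot2t\lambda\sqrt d\le t\sqrt d\,(n^C/s)^{j+1}.
\]
Since $(\zeta_r,\omega_r)$ has law $\nu_r\otimes\varphi$, this proves the lemma. \qed

\end{document}
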